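# Entropy-stable discontinuous Galerkin methods converge through shocks without limiters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the semi-discrete discontinuous Galerkin (DG) method and the entropy-stable nodal DG method of Chen and Shu for one-dimensional scalar conservation laws with convex flux. We prove convergence to discontinuous entropy solutions with $L^2$ error $O(h^{1/2}|\log h|)$, which is optimal up to the logarithm. No bound on the numerical solution is assumed. For the unmodified schemes the result holds for all bounded data when the degree is one, and for every degree when the shocks are weak and there are no sonic points. With the standard oscillation-free damping it holds for every degree and all bounded data. Explicit stationary states show that, for the undamped nodal scheme of degree at least two, neither restriction can be removed from an estimate that is uniform in the data.

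## 1. Introduction

Let $u^*$ be the entropy solution of
$$u_t+f(u)_x=0\quad\text{on }\mathbb R\times(0,\infty),\qquad u(\cdot,0)=u_0\in L^\infty(\mathbb R),$$
where $f\in C^2$ and $f''>0$. DG methods are made entropy stable so that they will capture $u^*$ after shocks form. There are two obstacles to proving that they do. The schemes have no maximum principle. Also, their entropy dissipation sees only the jumps between cells, and not the oscillations inside a cell.

### 1.1 Previous results

* **Entropy inequalities.** Jiang and Shu [11] proved a cell entropy inequality for the square entropy. Chen and Shu [2] constructed nodal schemes satisfying one for any prescribed entropy. For convex $f$, one inequality identifies a bounded strong limit as $u^*$ [7, 17]. Boundedness and compactness must come from elsewhere, for instance from a limiter [5].
* **Smooth solutions.** Chen, Liu and Shu [3] proved an $O(h^k)$ estimate for the schemes of [2, 13] with polynomial degree $k$. See also [18, 22, 23]. These results stop at the first shock.
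* **Schemes with added viscosity.** DG methods with a shock-capturing term converge, also in several dimensions and for nonconvex fluxes [10, 15]. Cockburn and Gremaud [4] obtained the $L^1$ rate $h^{1/4}$ for such a method.
* **Schemes with added damping.** The closest result is due to Wei and Shu [21]. They design a new damping term that controls oscillations inside cells. For strictly convex $f$ they prove strong convergence by compensated compactness, *assuming* a uniform $L^\infty$ bound. They note that the dissipation they use is absent from classical DG and from the oscillation-free DG (OFDG) method [14].

To my knowledge, no unconditional convergence theorem past shock formation was known for classical DG, for the Chen–Shu scheme, or for OFDG, for any degree $k\ge1$.

### 1.2 The schemes

The cells $I_j=(x_{j-1},x_j)$, $j\in\mathbb Z$, have lengths $h_j\in[\theta h,h]$, with $\theta>0$ fixed and $h\le1$. On each cell, $u_h(t)$ is a polynomial of degree at most $k$, where $k\ge1$. Let $\Pi_l$ be the cellwise $L^2$ projection onto degree $l$. We take $u_h(0)=\Pi_ku_0$.

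The interface flux is $\hat f_j=\hat f(u_h(x_j^-),u_h(x_j^+))$. We assume that $\hat f$ is consistent, locally Lipschitz, and an E-flux:
$$(b-a)\big(f(s)-\hat f(a,b)\big)\ge0\quad\text{for all $s$ between $a$ and $b$}.$$
Every monotone flux is an E-flux.

The **classical scheme** is
$$\int_{I_j}(\partial_tu_h+\Theta)\varphi-\int_{I_j}f(u_h)\varphi'+\hat f_j\varphi(x_j)-\hat f_{j-1}\varphi(x_{j-1})=0\qquad\forall\varphi\in\mathcal P^k. \tag{DG}$$
Its entropy is $U(u)=u^2/2$.

The **entropy-stable scheme** [2] uses any $U\in C^3$ with $U''>0$. Let $\zeta_0,\dots,\zeta_k$ be the Gauss–Lobatto nodes of $I_j$, with weights $\omega_i$ and differentiation matrix $D$. Put $u_i=u_h(\zeta_i)$. The scheme is
$$\dot u_i+\Theta(\zeta_i)+2\sum_lD_{il}f_S(u_i,u_l)=\frac{\delta_{ik}(f(u_k)-\hat f_j)-\delta_{i0}(f(u_0)-\hat f_{j-1})}{\omega_i}, \tag{ES}$$
where $f_S(a,b)=\int_a^bfU''\big/\int_a^bU''$ is the entropy-conservative flux. (In this formula only, $u_0$ denotes a nodal value.)

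**The unmodified schemes have $\Theta=0$.** We also allow a damping term
$$\Theta|_{I_j}=h_j^{-1}\sum_{l=1}^k\sigma_{j,l}\,(u_h-\Pi_{l-1}u_h),\qquad 0\le\sigma_{j,l}\le K(1+\|u_h\|_\infty).$$
The $\sigma_{j,l}$ are functions of $u_h$, Lipschitz on bounded subsets of $L^\infty$, uniformly in $j$. If $U\ne u^2/2$ we require $\sigma_{j,l}=0$ for $l\ge2$. This includes the ESOFDG scheme of [3, 13].

Two further hypotheses are used for large data:

**(Q)** $U=u^2/2$, $\;K^{-1}\le f''\le K$ on $\mathbb R$, and $|\hat f(a,b)-f(a)|\le K(1+|a|+|b|)|a-b|$.

**(OF)** For $1\le l\le k$, $\;\sum_{n\le l}\sigma_{j,n}\ge K^{-1}h^l\big(|[\partial_x^lu_h]_{j-1}|+|[\partial_x^lu_h]_j|\big)$, where $[\cdot]_j$ is the jump at $x_j$.

Burgers' equation with the square entropy and the Godunov, Engquist–Osher or local Lax–Friedrichs flux satisfies (Q). The OFDG damping of [14] satisfies (OF).

### 1.3 Results

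All constants may depend on $f,U,\hat f,k,\theta,K$.

**Theorem 1.** *Consider (DG) or (ES) in one of the following cases.*

**(a) Any degree, weak shocks.** *The values of $u_0$ lie in a compact interval $\mathcal R_0$ on which $f'\neq0$. There are $r>0$ and $T<\infty$ such that*
$$\operatorname*{osc}_{[x-r,x+r]}u^*(\cdot,t)\le\delta\qquad\text{for all }x\in\mathbb R,\ 0\le t\le T. \tag{W}$$
*Here $\delta=\delta(\mathcal R_0)>0$ is a constant, and $h\le h_0(\mathcal R_0,r,T)$. If $\operatorname{osc}u_0\le\delta$, one may take $T=\infty$ and $h_0=1$.*

**(b) Degree one, all data.** *$k=1$, (Q) holds, and $T=\infty$.*

**(c) Any degree with damping, all data.** *(Q) and (OF) hold, and $T=\infty$.*

*Then $u_h$ exists up to time $T$, and for all $t\le T$ and $x,x'\in\mathbb R$,*
$$\|u_h(t)\|_{L^\infty}\le C, \tag{1.1}$$
$$\Big|\int_x^{x'}(u_h-u^*)(\cdot,t)\Big|\le Ch\log(2+t/h), \tag{1.2}$$
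$$\int_x^{x+t}|u_h-u^*|^2(\cdot,t)\le Ch\log^2(2+t/h). \tag{1.3}$$
*The constant $C$ depends on $u_0$ only through $\mathcal R_0$ in case (a), and only through $\|u_0\|_\infty$ in cases (b) and (c). Moreover, $u_h\to u^*$ uniformly on compact sets of continuity points of $u^*$ in $\{0<t\le T\}$.*

Thus at each fixed $t>0$ the error is $O(h^{1/2}|\log h|)$ in $L^2_{\rm loc}$, and hence in $L^1_{\rm loc}$. Cases (a) and (b) need no damping, and $u_0$ need not have bounded variation.

Condition (W) concerns only the exact solution, and it does not limit the amplitude. For continuous periodic $u_0$ it holds for some $r$ whenever all shocks up to time $T$ have strength less than $\delta$. This follows by compactness from the upper semicontinuity of $(x,t)\mapsto[u^*(x^+,t),u^*(x^-,t)]$.

**Theorem 2 (sharpness).**

1. *The powers of $h$ in (1.2) and (1.3) cannot be improved.*
2. *Consider (ES) with any $k\ge2$, $U=u^2/2$ and $\Theta=0$. In each situation below there are uniformly bounded data $u_0=u_0^h$ such that $u_h$ is stationary, and $u_h(t)-u^*(t)$ does not tend to zero weakly for any $t>0$.*
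   * *(i) $f=u^2/2$, and the bound on $\|u_0\|_\infty$ is as small as we like. This also holds for (DG) with $k=2$.*
   * *(ii) $f$ is a suitable flux with $K^{-1}\le f''\le K$, and $u_0$ takes values in a fixed compact interval on which $f'>0$.*

The data in part 2 depend on $h$. Convergence of the undamped schemes with $k\ge2$ for a *fixed* datum with strong shocks or sonic points remains open. Systems, several dimensions and time discretization are not treated here.

### 1.4 Method

Let $H$ be a primitive of $u_h$. Let $V$ be a primitive of an exact compression wave that focuses at a chosen point. We estimate the relative entropy [6] of $u_h$ with respect to $V_x$, using the weight $e^{\lambda(V-H)/h}$. Differentiating this weight produces a negative quartic term, which controls long waves. The interface dissipation, with suitable correctors, controls short waves. The result is a Riccati inequality. It implies that $H$ obeys the Hopf–Lax formula up to a logarithm on every time scale. An iteration over scales then gives the maximum-norm bound.

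The quartic term is Tartar's [19]. Testing the entropy inequality with a function of $V-H$ is an idea of De Lellis, Otto and Westdickenberg [7], quantified by Lamy and Otto [12]. The jump corrector follows the hypocoercivity method [20]. Estimating primitives first is in the spirit of [16], and the iteration is modeled on large-scale regularity theory [1].

## 2. Local estimates

Write $u=u_h$. The change of variables $(x,t)\mapsto(x/h,t/h)$ preserves our class of schemes, so **in Sections 2–6 we take $h=1$.**

In case (a), choose $\nu>0$ so that $f'\ne0$ within distance $\nu$ of $\mathcal R_0$. In cases (b) and (c), put $\mathcal R_0=[-1,1]$ and $\nu=1$; large data are reduced to this range in Section 5. Let $\mathcal R_1$ and $\mathcal R_2$ be the closed $\nu$- and $2\nu$-neighborhoods of $\mathcal R_0$.

The constants $c,C$, and those implicit in $\lesssim$ and $\simeq$, depend only on:

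* $k,\theta,K,\mathcal R_0,\nu$;
* bounds on $\mathcal R_2$ for $|f|,|f'|,f'',1/f'',U'',1/U'',|U'''|$ and $|\hat f(a,b)-f(a)|/|a-b|$;
* in case (a), a lower bound for $|f'|$ on $\mathcal R_1$.

Let $Q_j$ be integration over $I_j$ for (DG), and Gauss–Lobatto quadrature for (ES). In both cases $Q_j$ is exact in degree $2k-1$, and $Q_j[p^2]\simeq\|p\|^2_{L^\infty(I_j)}$ for $p\in\mathcal P^k$.

Let $\bar u_j$ be the mean of $u$ on $I_j$. Define
$$a_j=f'(\bar u_j),\qquad o_j=\operatorname*{osc}_{I_j}u,\qquad \xi_j=\partial_x^ku|_{I_j},\qquad J_j^l=[\partial_x^lu]_j,\qquad J_j=(J_j^0,\dots,J_j^k).$$
On $I_j$, all $x$-derivatives of $u$ are $O(o_j)$. The interface and damping dissipations are
$$\Delta_j=\int_{u(x_j^-)}^{u(x_j^+)}(f(s)-\hat f_j)U''(s)\,ds,\qquad \Lambda_j=Q_j[\Theta\,U'(u)].$$
Both are nonnegative, as shown below. Put
$$d_j=(\Delta_{j-1}+\Delta_j+\Lambda_j)^{1/2},\qquad \rho_j=d_j+o_j^2,\qquad \beta_j=Q_j[U(u)]-\int_{I_j}U(u).$$
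For a sequence $(g_j)$ we write $\tilde g_j=g_j+g_{j+1}$.

Let $q'=U'f'$. Both schemes satisfy
$$\frac d{dt}\int_{I_j}u=\hat f_{j-1}-\hat f_j,\qquad \frac d{dt}Q_j[U(u)]=\Big[U'(u)(f(u)-\hat f)-q(u)\Big]_{x_{j-1}^+}^{x_j^-}-\Lambda_j. \tag{2.1}$$
For (DG), take $\varphi=1$ and $\varphi=u$. For (ES), multiply by $\omega_i$ and by $\omega_iU'(u_i)$, sum over $i$, and use the summation-by-parts identities of [2]:
$$2\sum_{i,l}\omega_iD_{il}f_S(u_i,u_l)=\big[f(u)\big]_{x_{j-1}^+}^{x_j^-},\qquad 2\sum_{i,l}\omega_iU'(u_i)D_{il}f_S(u_i,u_l)=\big[q(u)\big]_{x_{j-1}^+}^{x_j^-}.$$

By (2.1), there is a function $H$ with $H_x=u$ and $H_t(x_j,t)=-\hat f_j$ for all $j$. Define its residual
$$e=H_t+f(u).$$
Then $e(x_j^\pm)=f(u(x_j^\pm))-\hat f_j$, and $e_x=u_t+f(u)_x$ inside cells.

**Lemma 3.** *While $u$ takes values in $\mathcal R_1$,*
$$|e(x_j^\pm)|+|J_j^0|^2\lesssim\Delta_j^{1/2}\lesssim|J_j^0|, \tag{2.2}$$
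$$\|\Theta\|_{L^\infty(I_j)}^2\lesssim\sum_l\sigma_{j,l}\|u-\Pi_{l-1}u\|^2_{L^2(I_j)}\simeq\Lambda_j, \tag{2.3}$$
$$\|u_t+a_ju_x\|_{L^\infty(I_j)}+\|e\|_{L^\infty(I_j)}\lesssim\rho_j, \tag{2.4}$$
$$\int_{I_j}U'(u)_x\,e=\dot\beta_j+\Lambda_j,\qquad|\beta_j|\lesssim\xi_j^2+o_j^3. \tag{2.5}$$

*Proof.* Let $G$ be the maximum of $|f-\hat f_j|$ on the interval between the two traces at $x_j$. Then $G\lesssim|J_j^0|$. Since $f$ is Lipschitz, $|f-\hat f_j|\ge G/2$ on a subinterval of length at least $cG$. The E-flux condition therefore gives $G^2\lesssim\Delta_j\lesssim|J_j^0|^2$. The second difference of $f$ across this interval is at most $4G$ and at least $c|J_j^0|^2$. This proves (2.2).

If $U=u^2/2$, exactness gives $Q_j[(u-\Pi_{l-1}u)u]=Q_j[(u-\Pi_{l-1}u)^2]$. For general $U$,
$$Q_j[(u-\bar u_j)U'(u)]=Q_j\big[(u-\bar u_j)(U'(u)-U'(\bar u_j))\big].$$
Since the $\sigma_{j,l}$ are bounded, (2.3) follows.

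On $I_j$ we have $f(u)_x=a_ju_x+O(o_j^2)$. Integration by parts turns (DG) into
$$\int_{I_j}(u_t+f(u)_x+\Theta)\varphi=\big[e\varphi\big]_{x_{j-1}^+}^{x_j^-}.$$
For (ES), Taylor expansion gives $f_S(u_i,u_l)=f(\bar u_j)+a_j\big(\tfrac12(u_i+u_l)-\bar u_j\big)+O(o_j^2)$. Hence
$$2\sum_lD_{il}f_S(u_i,u_l)=a_ju_x(\zeta_i)+O(o_j^2).$$
In both cases (2.2) and (2.3) show that the polynomial $u_t+a_ju_x$ is $O(\rho_j)$. So $e_x=O(\rho_j)$, and (2.4) follows from (2.2).

Finally,
$$\frac d{dt}\int_{I_j}U(u)=\big[U'(u)e-q(u)\big]_{x_{j-1}^+}^{x_j^-}-\int_{I_j}U'(u)_xe.$$
Subtracting this from (2.1) gives the identity in (2.5). For the bound, expand $U$ to second order about $\bar u_j$. The resulting polynomial in $x$ is integrated exactly, except for its term of degree $2k$, whose coefficient is $O(\xi_j^2)$. The remainder is $O(o_j^3)$. ∎

By (2.2),
$$\tilde o_j+|J_j|+|a_{j+1}-a_j|\lesssim\tilde o_j+|J_j^0|\lesssim\tilde\rho_j^{1/2}. \tag{2.6}$$

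The next lemma recovers dissipation that the entropy inequality does not show.

**Lemma 4.** *There are constants $\alpha_l$, depending only on $k$, such that $\gamma_j=a_j\sum_{l=0}^{k-1}\alpha_lJ_j^lJ_j^{l+1}$ satisfies, while $u$ takes values in $\mathcal R_1$,*
$$\dot\gamma_j\le-|a_jJ_j|^2+C\tilde\rho_j^2. \tag{2.7}$$
*In addition,*
$$\frac d{dt}\xi_j^3\le-c\,o_j^4+Cd_j^2\quad\text{in case (b)},\qquad\qquad |J_j|^4\lesssim\tilde d_j^{\,2}\quad\text{in case (c)}. \tag{2.8}$$

*Proof.* Differentiate the polynomial $u_t+a_ju_x$ in $x$ and take jumps. By (2.4) and (2.6), with $J^{k+1}=0$,
$$\dot J_j^l=-a_jJ_j^{l+1}+O(\tilde\rho_j),\qquad|\dot a_j|\lesssim|a_j|o_j+\rho_j.$$
Put $F_l(J)=(J^{l+1})^2+J^lJ^{l+2}$. Using (2.6) again,
$$\dot\gamma_j=-a_j^2\sum_l\alpha_lF_l(J_j)+O\big(|a_jJ_j|\tilde\rho_j+\tilde\rho_j^2\big).$$

Choose $\alpha_{k-1}=1$, and then $\alpha_{k-2},\dots,\alpha_0$ in turn, so that $\sum_{n\ge l}\alpha_nF_n$ is positive definite on the subspace $\{J^0=\dots=J^l=0\}$. A large $\alpha_l$ achieves this. Indeed, on that subspace $F_l=(J^{l+1})^2$, and the sum already chosen is positive definite where also $J^{l+1}=0$. After multiplying all $\alpha_l$ by a constant,
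$$\sum_l\alpha_lF_l(J)\ge2|J|^2-C|J^0|^2.$$
Also $|a_jJ_j^0|\le|[f(u)]_j|+C(o_j+|J_j^0|)|J_j^0|\lesssim\rho_j$, by (2.2). Young's inequality now gives (2.7).

In case (b), a direct computation gives
$$\frac{h_j^3}{n}\dot\xi_j=\int_{I_j}f(u)-\frac{h_j}2(\hat f_{j-1}+\hat f_j)+O(\|\Theta\|_{L^\infty(I_j)}),$$
with $n=12$ for (DG) and $n=4$ for (ES). Replacing the two numerical fluxes by the inner traces of $f(u)$ costs $O(d_j)$. What remains is the error of the trapezoidal rule for a convex function. Thus $\dot\xi_j\le-c\xi_j^2+Cd_j$. Multiply by $3\xi_j^2$ and use Young's inequality and $o_j=h_j|\xi_j|$.

In case (c), for $l\ge1$ we have $|J_j^l|\lesssim\|u-\Pi_{l-1}u\|_{L^2(I_j\cup I_{j+1})}$. So (OF) and (2.3) give $|J_j^l|^4\lesssim|J_j^l|^3\lesssim\Lambda_j+\Lambda_{j+1}$. For $l=0$ use (2.2). ∎

## 3. The weighted estimate

We call $u$ **regular** on a time interval if it takes values in $\mathcal R_1$ there and, in case (a) only, also satisfies $\sup_j|J_j|\le\varepsilon_*$. The constant $\varepsilon_*$ is fixed in Proposition 5. Section 5 proves that $u$ is regular.

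Fix a point $(z,t_1)$. For $t\le t_1-1$ define
$$V(x,t)=\min_{p\in\mathcal R_2}\big[p(x-z)+(t_1-t)f(p)\big],\qquad v=V_x,\qquad\kappa=\frac1{t_1-t}\le1.$$
The minimizer is $p=v$, and $V_t=-f(v)$. Thus $v$ is a Lipschitz solution of $v_t+f(v)_x=0$.

On the *fan* $\{x:\kappa(z-x)\in f'(\mathcal R_2)\}$ we have $f'(v)=\kappa(z-x)$, so $-v_x\simeq\kappa$ there. To the left of the fan $v=\max\mathcal R_2$, and to the right $v=\min\mathcal R_2$.

For $0<\lambda\le1$ put
$$w=u-v,\qquad W=V-H,\qquad\phi=e^{\lambda W},\qquad Z=\int_{\mathbb R}\phi\,dx.$$
If $u$ is regular, then $|W_x|\lesssim1$, and $W$ decreases at rate at least $\nu$ as $x$ moves away from the fan. So $\phi$ decays exponentially, which justifies the sums and integrations by parts below.

**Proposition 5.** *There are constants $\varepsilon_*,\lambda_0\in(0,1]$ with the following property. If $u$ is regular on $[s,t]$, $t\le t_1-1$ and $0<\lambda\le\lambda_0$, then*
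$$\frac1{Z(t)}\int\phi\,w^2(x,t)\,dx\lesssim\frac1\lambda\Big(\frac1{1+t-s}+\frac1{t_1-t}\Big), \tag{3.1}$$
$$|\log Z(t)-\log Z(s)|\lesssim\log(2+t-s). \tag{3.2}$$

*Proof.* Put $\phi_j=\phi(x_j)$, and for sequences define
$$\|g\|_p^p=Z^{-1}\sum_j\phi_j|g_j|^p.$$
Values of $\phi$ at distance $O(1/\lambda)$ are comparable. Hence $\sum_j\phi_j\simeq Z$, and shifting a sequence by at most $1/\lambda$ indices changes these norms by a bounded factor.

Let $m_j=\kappa+\sup_{I_j}|w|$. On each cell, $w$ is within $O(\kappa)$ of the polynomial $u-v(x_j)$. Therefore
$$m_j^4\lesssim\int_{I_j}w^4+\kappa^4,\qquad o_j\lesssim m_j,\qquad|J_j|\lesssim\tilde m_j.$$
Since $\phi_x=-\lambda w\phi$, we have $|\phi-\phi_j|\lesssim\lambda m_j\phi_j$ on $I_j$. Since $\dot\phi_j=\lambda(\hat f_j-f(v(x_j)))\phi_j$, we have both
$$|\dot\phi_j|\lesssim\lambda\phi_j\tilde m_j\qquad\text{and}\qquad|\dot\phi_j|\lesssim\lambda\phi_j(\rho_j+|a_j|m_j+m_j^2). \tag{3.3}$$
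We abbreviate
$$M=\|m\|_4^2,\qquad R=\|\rho\|_2,\qquad N=\|aJ\|_2.$$

**Step 1: relative entropy.** For a function $F$ write $F(u|v)=F(u)-F(v)-F'(v)(u-v)$. Let
$$\eta=U(u|v),\qquad\psi=q(u)-q(v)-U'(v)(f(u)-f(v)).$$
Inside each cell, $u_t+f(u)_x=e_x$ gives
$$\eta_t+\big(\psi-(U'(u)-U'(v))e\big)_x=-U'(u)_x\,e+U'(v)_x\big(e-f(u|v)\big).$$
The function $f(u)-e=-H_t$ is continuous in $x$. So the flux on the left has jump $[q(u)+U'(u)(\hat f_j-f(u))]_j=-\Delta_j$ at $x_j$.

Multiply by $\phi$ and integrate, using $\phi_t=\lambda(f(u)-f(v)-e)\phi$:
$$\begin{aligned}\frac d{dt}\int\phi\eta={}&-\lambda\int\phi\big[w\psi-(f(u)-f(v))\eta\big]-\sum_j\phi_j\Delta_j-\sum_j\int_{I_j}\phi\,U'(u)_xe\\&+\lambda\int\phi\,e\big[w(U'(u)-U'(v))-\eta\big]+\int\phi\,U'(v)_x\big(e-f(u|v)\big).\end{aligned} \tag{3.4}$$
The first bracket is coercive:
$$w\psi-(f(u)-f(v))\eta=\frac12\int_v^u\!\!\int_v^u(f'(p)-f'(p'))(U'(p)-U'(p'))\,dp\,dp'\ge cw^4.$$
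By (2.4) and (2.5),
$$\int_{I_j}\phi\,U'(u)_xe=\phi_j(\dot\beta_j+\Lambda_j)+O(\lambda\phi_jm_j^2\rho_j).$$
The second line of (3.4) is at most $CZ\big(\lambda MR+\kappa(M+R)\big)$. By (2.5) and (3.3),
$$|\dot\phi_j\beta_j|\lesssim\lambda\phi_j\big(m_j^2\rho_j+m_j|a_j|\xi_j^2\big).$$
Thus $E_0=\int\phi\eta+\sum_j\phi_j\beta_j$ satisfies
$$\dot E_0/Z\le-c\lambda M^2-c\|d\|_2^2+C\lambda MR+C\kappa(M+R)+C\kappa^4+C\lambda\|ma\xi^2\|_1. \tag{3.5}$$

**Step 2: the quadrature error.** We claim that
$$\|ma\xi^2\|_1\lesssim M(N+R+\kappa+\lambda M). \tag{3.6}$$
Put $X=|a|^{1/3}|\xi|^{2/3}$ and $Y=|a|X\xi$, so that $Y\xi=X^4$. As a function of $(a,\xi)$, $Y$ is $C^1$, with $|\partial_aY|\lesssim X|\xi|$ and $|\partial_\xi Y|\lesssim X|a|$.

Join $(a_j,\xi_j)$ to $(a_{j+1},\xi_{j+1})$ by two segments. As the intermediate point take, in each coordinate, the entry of smaller modulus. Along this path $X\le\tilde X_j$. Since $\xi_{j+1}-\xi_j=J_j^k$, (2.6) yields
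$$|Y_{j+1}-Y_j|\lesssim\tilde X_j\big(|a_jJ_j|+\tilde\rho_j\big).$$

Let $b_j=\partial_x^{k-1}u(x_{j-1}^+)$ if $k\ge2$, and $b_j=w(x_{j-1}^+)$ if $k=1$. Then $|b_j|\lesssim m_j$ and
$$h_j\xi_j=b_{j+1}-b_j-J_j^{k-1}+O(\kappa).$$
Multiply by $\phi_jY_j$ and sum by parts, using $|Y_j|\lesssim|a_j|X_jm_j$. This gives
$$\sum_j\phi_jX_j^4\lesssim\sum_j\phi_j\tilde X_j\tilde m_j\big(|a_jJ_j|+\tilde\rho_j+\kappa+\lambda\tilde m_j^2\big).$$
By Hölder's inequality, $\|X\|_4^3\lesssim\|m\|_4(N+R+\kappa+\lambda M)$. Since $\|ma\xi^2\|_1\le\|m\|_4\|X\|_4^3$, the claim follows.

For small $\lambda$, (3.5), (3.6) and Young's inequality give
$$\dot E_0/Z\le-c\lambda M^2-c\|d\|_2^2+C\lambda(R^2+N^2)+C\kappa^2/\lambda. \tag{3.7}$$

**Step 3: correctors.** Let $\Gamma=\sum_j\phi_j\gamma_j$ and $\Xi=\sum_j\phi_j\xi_j^3$. By (3.3), $|\dot\phi_j\gamma_j|\lesssim\lambda\phi_j\tilde m_j^2|a_jJ_j|$. So Lemma 4 gives
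$$\dot\Gamma/Z\le-\tfrac12N^2+CR^2+C\lambda^2M^2.$$
In case (b) it also gives
$$\dot\Xi/Z\le-c\|o\|_4^4+C\|d\|_2^2+C\lambda M^2. \tag{3.8}$$
Fix $K_1$ so large that, for small $\lambda$, $E_1=E_0+K_1\lambda\Gamma$ satisfies
$$\dot E_1/Z\le-c\lambda M^2-c\|d\|_2^2-\lambda N^2+C\lambda R^2+C\kappa^2/\lambda. \tag{3.9}$$

**Step 4: normalization.** Define
$$y=\frac{E_1+K_2\lambda\Xi}{Z}+K_0\kappa^2.$$
Here $K_2=0$ in cases (a) and (c). In case (b), $K_2$ is chosen in Step 5.

With $p=v(x_j)$, exactness of $Q_j$ on $\mathcal P^k$ gives
$$\int_{I_j}U(u|p)+\beta_j=Q_j[U(u|p)]\simeq\|u-p\|_{L^\infty(I_j)}^2.$$
Also $|\eta-U(u|p)|\lesssim\kappa m_j$ on $I_j$, and $|\gamma_j|+|\xi_j|^3\lesssim\tilde m_j^2$. Hence we can fix $K_0$ so that, whenever $\lambda(1+K_2)$ is small,
$$y\simeq\|m\|_2^2\lesssim M\lesssim1, \tag{3.10}$$
with constants independent of $K_2$.

Next, $\lambda\int\phi f'(v)w=-\int f'(v)\phi_x=\int\phi\,f'(v)_x$. Therefore
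$$\frac{\dot Z}Z=\frac\lambda Z\int\phi\,f(u|v)+O(\lambda R+\kappa). \tag{3.11}$$
The integral is nonnegative, and $|\dot Z/Z|\lesssim1$. So differentiating $1/Z$ and $\kappa^2$ contributes at most $CM(\lambda R+\kappa)+C\kappa^2$ to $\dot y$.

Combine this with (3.9), Young's inequality and $R^2\le2\|d\|_2^2+2\|o\|_4^4$. For small $\lambda$ we obtain
$$\dot y+c_1\lambda(M^2+R^2)\le C\kappa^2/\lambda+\mathcal E,$$
where
$$\mathcal E=C_1\lambda\|o\|_4^4-c_1\lambda M^2-c_1\|d\|_2^2-\lambda N^2+K_2\lambda\dot\Xi/Z.$$
The constants $c_1,C_1>0$ do not depend on $K_2$, $\varepsilon_*$ or $\lambda$.

**Step 5: oscillations inside cells.** We arrange that $\mathcal E\le C\kappa^4$.

In case (b), use (3.8). First choose $K_2$ large enough to cancel $C_1\lambda\|o\|_4^4$, and then choose $\lambda_0$ small. This gives $\mathcal E\le0$.

In the other cases, let $L\ge1$ be an integer. Extend $u|_{I_j}$ as a polynomial $P$ to $\Omega=(x_{j-1},x_{j+L})$. On $\Omega$,
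$$|u-P|\le C_L\sum_{i=j}^{j+L}|J_i|,\qquad|v-v(x_j)|\lesssim L\kappa.$$
The inverse inequality on $\Omega$ gives
$$o_j^4\le\|P'\|^4_{L^\infty(\Omega)}\lesssim L^{-5}\int_\Omega|P-v(x_j)|^4\lesssim L^{-5}\sum_{i=j}^{j+L}m_i^4+\kappa^4+C_L\sum_{i=j}^{j+L}|J_i|^4.$$
Hence, for $\lambda\le1/L$,
$$\|o\|_4^4\le CL^{-4}M^2+C\kappa^4+C_L\|J\|_4^4,$$
with $C$ independent of $L$. Fix $L$ so that $C_1CL^{-4}\le c_1$. It remains to absorb $C_1C_L\lambda\|J\|_4^4$.

* In case (a), $|a_j|\ge c$, so $\|J\|_4^4\lesssim\varepsilon_*^2N^2$. Choose $\varepsilon_*$ small.
* In case (c), $\|J\|_4^4\lesssim\|d\|_2^2$ by (2.8). Choose $\lambda_0$ small.

In view of (3.10), we have proved in every case that
$$\dot y+c\lambda(y^2+R^2)\le C\kappa^2/\lambda,\qquad0\le y\le C. \tag{3.12}$$

**Step 6: integration.** For $t'\in[s,t]$ let $\chi(t')=(1+t'-s)^{-1}+\kappa(t')$. Then
$$|\dot\chi|\le\chi^2,\qquad\chi(s)\ge1,\qquad\int_s^t\chi\lesssim\log(2+t-s).$$
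For a large constant $C'$, the function $C'\chi/\lambda$ is a supersolution of $\dot y+c\lambda y^2=C\kappa^2/\lambda$ and exceeds $y$ at time $s$. So $y\lesssim\chi/\lambda$. With (3.10), this proves (3.1).

Now divide (3.12) by $\chi$ and integrate by parts:
$$c\lambda\int_s^t\frac{R^2}\chi\le\frac{y(s)}{\chi(s)}+\int_s^t\Big(y+\frac{C\chi}\lambda\Big)\lesssim\frac{\log(2+t-s)}\lambda.$$
By the Cauchy–Schwarz inequality, $\lambda\int_s^tR\lesssim\log(2+t-s)$. By (3.11), $|\dot Z/Z|\lesssim\lambda y+\lambda R+\kappa$. Integrating gives (3.2). ∎

## 4. Two consequences

For a Lipschitz function $g$ with $g'\in\mathcal R_1$, the Hopf–Lax formula is
$$S_\tau g(z)=\min_x\Big\{g(x)+\max_{p\in\mathcal R_2}\big[p(z-x)-\tau f(p)\big]\Big\}.$$
Restricting $p$ to $\mathcal R_2$ changes nothing, because minimizers satisfy $(z-x)/\tau\in f'(\mathcal R_1)$. We use the following classical facts [6, 8].

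* $S_\tau$ is a semigroup, and it is a contraction for the supremum distance.
* $(S_\tau g)'$ is the entropy solution at time $\tau$ with datum $g'$. It obeys the maximum principle.
* $\|S_\tau g-g\|_\infty\lesssim\tau$, and $(S_\tau g)''\le C/\tau$ (Oleinik's inequality).

**Lemma 6.** *If $u$ is regular on $[s,t]$, then*
$$\|H(t)-S_{t-s}H(s)\|_\infty\lesssim\log(2+t-s).$$

*Proof.* Take $\lambda=\lambda_0$, $t_1=t+1$, and any $z$. At a time $t'\in[s,t]$,
$$\max_xW=-\big(S_{t_1-t'}H(t')\big)(z).$$
The function $W$ is Lipschitz, and it decreases at rate at least $\nu$ outside a fan of length $O(t_1-t')$. Hence
$$e^{\lambda\max W}\lesssim Z(t')\lesssim(t_1-t')\,e^{\lambda\max W}.$$
So (3.2) gives $|S_1H(t)-S_{1+t-s}H(s)|(z)\lesssim\log(2+t-s)$. Conclude with $\|S_1g-g\|_\infty\lesssim1$. ∎

From now on assume that $u_0$ takes values in $\mathcal R_0$. Since $\Pi_k$ preserves cell means, $u_0$ has a primitive $H^*(0)$ that agrees with $H(0)$ at every $x_j$. Put $H^*(t)=S_tH^*(0)$, so that $H^*_x=u^*$. If $u$ is regular on $[0,t]$, then Lemma 6 and contraction give
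$$\|H(t)-H^*(t)\|_\infty\lesssim\log(2+t). \tag{4.1}$$

The next lemma turns flatness of $H$ into strong control of $u$.

**Lemma 7.** *There are constants $c_0\le1/2$ and $C_0\ge1$ with the following property. Let $u$ be regular on $[0,t]$. Let $1/\lambda_0\le B\le\tau\le t$, $\ell=\sqrt{B\tau}$ and $p\in\mathcal R_0$. Suppose that*
$$|H(x,t)-H(x_*,t)-p(x-x_*)|\le B+c_0\frac{|x-x_*|^2}\tau\qquad\text{for }|x-x_*|\le C_0\tau. \tag{4.2}$$
*Then*
$$\int_{x_*-\ell}^{x_*+\ell}|u(x,t)-p|^2\,dx\lesssim B\ell/\tau.$$

*Proof.* Take $\lambda=1/B$, $t_1=t+\tau$ and $z=x_*+\tau f'(p)$. Then $x_*$ lies in the fan at time $t$, and $v(x_*,t)=p$. Choose $c_0$ so that $v_x\le-4c_0/\tau$ in the fan. Choose $C_0\ge|\mathcal R_1|/c_0$. Then the inequality in (4.2) holds automatically for $|x-x_*|>C_0\tau$.

In the fan,
$$W(x)-W(x_*)\le B-c_0|x-x_*|^2/\tau.$$
Outside the fan, $W$ decreases at rate at least $\nu$. Hence $Z\lesssim(\ell+B)\phi(x_*)\lesssim\ell\phi(x_*)$.

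For $|x-x_*|\le\ell$ we have $|v-p|\lesssim\ell/\tau$ and $W(x)-W(x_*)\ge-CB$. So $\phi/Z\gtrsim1/\ell$ there. Now (3.1) with $s=0$ gives
$$\int_{x_*-\ell}^{x_*+\ell}w^2\lesssim B\ell/\tau.$$
Since $|v-p|^2\lesssim B/\tau$ on this interval, the lemma follows. ∎

## 5. The maximum-norm bound

**Lemma 8.** *For each $\varepsilon>0$ there are $\delta\in(0,1]$, $\tau$ and $r_0$ with the following property. Let $u$ be regular on $[0,t]$, let $p\in\mathcal R_0$, and put*
$$r(t)=r_0\sqrt{(2+t)\log(2+t)}.$$
*Suppose that on the interval $\{|x-x_*|\le r(t)\}$,*
$$|u^*(\cdot,t)-p|\le\delta\ \text{ if }t\ge\tau,\qquad\qquad|u_0-p|\le\delta\ \text{ if }t<\tau.$$
*Then $|u(x,t)-p|\le\varepsilon$ for $|x-x_*|\le1$.*

*Proof.* Let $\tau=2^{n_0}$, with $n_0$ large to be chosen, and let $\delta\le\tau^{-1/2}$.

*The case $t\ge\tau$.* Let $n_1$ be the least integer with $2^{n_1}\ge t$. Define
$$G_n=S_{2^n}H(t-2^n)\quad(n_0\le n<n_1),\qquad G_{n_1}=H^*(t).$$
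By Lemma 6 and (4.1), $\|G_n-H(t)\|_\infty\lesssim n$.

Put $\ell_n=\sqrt{n2^n}$. For $n<n_1$, Oleinik's inequality gives, for almost every $x$,
$$\frac{G_n(x+\ell_n)-G_n(x)}{\ell_n}-\frac{C\ell_n}{2^n}\le G_n'(x)\le\frac{G_n(x)-G_n(x-\ell_n)}{\ell_n}+\frac{C\ell_n}{2^n}.$$
Replacing $G_n$ by $G_{n+1}$ in the difference quotients costs $O(n/\ell_n)$. Therefore
$$|G_n'(x)-p|\le\operatorname*{ess\,sup}_{|x'-x|\le\ell_n}|G_{n+1}'(x')-p|+C\sqrt{n2^{-n}}.$$
These errors are summable in $n$. Choose $r_0$, depending on $\tau$, so that $r(t)\ge C_0\tau+\sum_{n_0\le n<n_1}\ell_n$. Iterating gives
$$|G_{n_0}'-p|\le\delta+C\sqrt{n_0/\tau}\lesssim\sqrt{n_0/\tau}\qquad\text{on }|x-x_*|\le C_0\tau.$$

So the left side of (4.2) is at most $Cn_0+C\sqrt{n_0/\tau}\,|x-x_*|$. By Young's inequality, (4.2) holds with $B=C'n_0$. For large $n_0$ we have $1/\lambda_0\le B\le\tau$ and $\sqrt{B\tau}\ge2$. Lemma 7 and the inverse inequality on single cells give
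$$\sup_{|x-x_*|\le1}|u(x,t)-p|^2\lesssim n_0^{3/2}2^{-n_0/2}.$$
Fix $n_0$ so that this bound is at most $\varepsilon^2$.

*The case $t<\tau$.* By Lemma 3,
$$\|u_t\|_{L^\infty(I_j)}\lesssim\max_{|i-j|\le1}\|u-p\|_{L^\infty(I_i)}.$$
Apply Gronwall's inequality to $\Phi(t)=\sup_je^{-|x_j-x_*|}\|u(t)-p\|_{L^\infty(I_j)}$. We get
$$\Phi(t)\le e^{C\tau}\Phi(0)\lesssim e^{C\tau}(\delta+e^{-r_0}).$$
Since $\tau$ is already fixed, it suffices to decrease $\delta$ and increase $r_0$. ∎

**Proof of Theorem 1, except (1.3).** Fix $\varepsilon\le\nu/2$ so small that $|u-p|\le\varepsilon$ on $I_j\cup I_{j+1}$ implies $|J_j|\le\varepsilon_*/2$. Let $\delta$ be given by Lemma 8. This is the $\delta$ of the theorem.

*Case (a).* In the rescaled variables, (W) holds with radius $r/h$ up to time $T/h$. The radius $r(t)$ of Lemma 8 is at most $r/h$ for all $t\le T/h$, once $h$ is small. So the hypothesis of Lemma 8 on $u^*$ or $u_0$ holds at every $(x_*,t)$, for some $p\in\mathcal R_0$. If $\operatorname{osc}u_0\le\delta$, it holds for all $h$ and $t$, by the maximum principle.

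The scheme is an ordinary differential equation in the Banach space of bounded piecewise polynomials. Its right side is Lipschitz on bounded sets. So $u$ is continuous in the maximum norm, and it can be continued as long as it stays bounded.

The bound on $\Phi(0)$ above does not use regularity, and it shows that $u(0)$ is regular. Suppose $u$ is regular on $[0,t]$. By Lemma 8, $u(t)$ takes values within $\nu/2$ of $\mathcal R_0$, and $\sup_j|J_j|\le\varepsilon_*/2$. Hence $u$ stays regular slightly beyond $t$. Regularity is a closed condition, so it holds on the whole time interval.

*Cases (b) and (c).* For $A\ge1$, the function $A^{-1}u(x,t/A)$ solves the scheme with
$$f_A(p)=A^{-2}f(Ap),\qquad\hat f_A(a,b)=A^{-2}\hat f(Aa,Ab),$$
and with damping coefficients $\sigma_{j,l}/A$. The upper bound on the damping, (Q) and (OF) are preserved. All the bounds listed at the start of Section 2 hold uniformly in $A$. Hence $\delta$ does not depend on $A$.

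Take $A=\max(1,2\|u_0\|_\infty/\delta)$. The rescaled datum lies in $[-1,1]$ and has oscillation at most $\delta$. The argument for case (a) then shows that the rescaled solution is regular for all time.

*Conclusion.* In all cases regularity gives (1.1), and (4.1) gives (1.2) after undoing the scalings. Finally, Lemma 8 may now be applied with any $\varepsilon$. In the original variables, its radius and its waiting time tend to zero with $h$, uniformly for bounded times. This proves uniform convergence on compact sets of continuity points. ∎

## 6. The $L^2$ estimate

We prove (1.3). In the rescaled variables we must show that, for every interval $\Omega$ of length $t$,
$$\int_\Omega|u-u^*|^2(\cdot,t)\lesssim\log^2(2+t).$$
Let
$$B=\max\big(1/\lambda_0,\ 4\|H(t)-H^*(t)\|_\infty\big)\lesssim\log(2+t).$$
If $t\le B$, the claim follows from boundedness. So assume $t>B$.

Let $\mu$ be the measure $|u^*_x(\cdot,t)|$, restricted to the closed $C_0t$-neighborhood of $\Omega$. Oleinik's inequality and the boundedness of $u^*$ give $\mu(\mathbb R)\lesssim1$.

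For $B\le\tau\le t$ put $\ell=\sqrt{B\tau}$. Call a point $x_*\in\Omega$ *$\tau$-good* if
$$\mu([x_*-s,x_*+s])\le c_0s/\tau\qquad\text{for all }s\ge\ell,$$
and *$\tau$-bad* otherwise.

*Good points.* Let $x_*$ be $\tau$-good and put $p=u^*(x_*^+,t)$. For $|x-x_*|\le C_0\tau$,
$$|u^*(x,t)-p|\le c_0\max(|x-x_*|,\ell)/\tau.$$
Integrating, and using $c_0\le1/2$ and $2\|H-H^*\|_\infty\le B/2$, we obtain (4.2). Lemma 7 then gives
$$\int_{x_*-\ell}^{x_*+\ell}|u-u^*|^2\lesssim B\ell/\tau. \tag{6.1}$$

*Bad points.* Each $\tau$-bad point is the center of an interval of radius $s\ge\ell$ whose $\mu$-mass exceeds $c_0s/\tau$. By the Vitali covering lemma, the $\ell$-neighborhood of the $\tau$-bad set has Lebesgue measure $O(\tau)$.

*Summation over scales.* Let $\tau_n=2^{-n}t$ and $\ell_n=\sqrt{B\tau_n}$ for $0\le n\le n_1$, where $n_1$ is now the last index with $\tau_n\ge B$. Let $\Omega_n$ be the set of points of $\Omega$ for which $n$ is the first index at which they are $\tau_n$-good.

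The $\ell_n$-neighborhood of $\Omega_n$ has measure $O(\tau_n)$. For $n=0$ this is clear. For $n\ge1$ it holds because the points of $\Omega_n$ are $\tau_{n-1}$-bad. So a maximal $\ell_n$-separated subset of $\Omega_n$ has $O(\tau_n/\ell_n)$ points. The intervals of radius $\ell_n$ about these points cover $\Omega_n$. By (6.1), they contribute $O(B)$ to the integral.

The remaining points of $\Omega$ are $\tau_{n_1}$-bad. They have measure $O(\tau_{n_1})=O(B)$, and the integrand is bounded. In total,
$$\int_\Omega|u-u^*|^2\lesssim(n_1+2)B\lesssim\log^2(2+t).$$
This completes the proof of Theorem 1. ∎

**Remark.** The proof uses only two properties of the initial projection. It is stable in the maximum norm on each cell and reproduces constants, and it changes the primitive by $O(h)$. Nodal interpolation of a right-continuous $u_0\in BV(\mathbb R)$ has both properties. So Theorem 1 also holds for that initialization, with all constants depending in addition on the total variation of $u_0$.

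## 7. Proof of Theorem 2

**Part 1.** Let $u^*$ be a single shock between constant states, with nonzero speed. For small $h$, the shock lies in the middle third of a cell for at least a quarter of the times $t\in[1,2]$. At such a time, scaling and compactness show that every polynomial $P\in\mathcal P^k$ on that cell $I_j$ satisfies
$$\int_{I_j}|P-u^*|^2\ge ch,\qquad\sup_{x,x'\in I_j}\Big|\int_x^{x'}(P-u^*)\Big|\ge ch.$$

**Part 2.** Use a uniform mesh with $x_0=0$. Suppose that $b'<b$ and
$$f_S(b,b')=f(b). \tag{7.1}$$
Fix an interior Lobatto node $\zeta_i$; one exists because $k\ge2$. In each cell to the left of $0$, let $u_h$ equal $b'$ at $\zeta_i$ and $b$ at all other nodes. To the right of $0$, let $u_h=b$.

All traces equal $b$, so the right side of (ES) vanishes. Every two-point flux equals $f(b)$, except for $f_S(b',b')$. That value is multiplied by $D_{ii}$, which is zero at an interior Lobatto node. The rows of $D$ sum to zero, so $u_h$ is stationary.

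Let $u_0^h$ be any uniformly bounded data with $\Pi_ku_0^h=u_h$. As $h\to0$, the primitives of $u_h$ and $u_0^h$ converge uniformly to the primitive of a step function. Its right state is $b$, and its left state is
$$b-(b-b')\omega_i/h<b,$$
which does not depend on $h$. By the contraction property of $S_t$, $u^*(t)$ converges weakly to the corresponding rarefaction wave. But $u_h(t)$ converges weakly to the step function. It remains to realize (7.1) in the two situations.

*(i)* For Burgers' flux, $f_S(b,b')=(b^2+bb'+b'^2)/6$. So (7.1) holds with $b'=-2b$, for every $b>0$. Take $u_0^h=u_h$.

For (DG) with $k=2$, use instead $u_h=b(5s^2-3)/2$ in the left cells, where $s\in[-1,1]$ is the reference coordinate. Its traces equal $b$, and its mean is $-2b/3<b$. The product $u_h\partial_su_h$ is a multiple of the Legendre polynomial of degree three, so it is orthogonal to $\mathcal P^2$. Hence $u_h$ is stationary, and the same argument applies.

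*(ii)* Let $L_0,\dots,L_k$ be the Lagrange basis for the Lobatto nodes on the reference cell. Fejér's inequality [9] states that $\sum_lL_l^2\le1$ on the cell. So $1-L_i\ge0$, with equality only at $\zeta_i$.

Choose a bounded function $g$ that equals $1$ near $\zeta_i$ and is orthogonal to $\mathcal P^k$. For a small fixed $\epsilon\in(0,1)$,
$$1-(1+\epsilon)L_i+2\epsilon g\ge\epsilon.$$
Use this function as $u_0^h$ in the left cells, and put $u_0^h=1$ on the right. Its projection is the state $u_h$ above, with $b=1$ and $b'=-\epsilon$.

Let $F\in C^2$ be convex, with $F''$ bounded, $F=0$ on $[0,\infty)$ and $F>0$ on $(-\infty,0)$. Put $f(p)=p^2/2+AF(p)$. The mean of $p^2/2$ over $[-\epsilon,1]$ is less than $1/2$. So there is $A>0$ for which the mean of $f$ over $[-\epsilon,1]$ equals $f(1)=1/2$. This is (7.1). Finally, $f'\ge\epsilon$ on a fixed compact interval containing the values of $u_0^h$. ∎
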